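\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=3cm, a4paper]{geometry}

\def\norm#1{\|#1\|}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\vs}{\varsigma}
\newcommand{\ph}{\varphi}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sD}{\mathsf D}
\newcommand{\sN}{\mathsf N}
\newcommand{\oo}{\mathfrak o}
\newcommand{\av}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
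\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Failure of Prandtl's rate]{Failure of Prandtl's rate in the inviscid limit of the Navier-Stokes equations with smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inviscid limit of the three-dimensional Navier-Stokes equations in a periodic circular pipe with the no-slip condition, for a fluid initially at rest. Prandtl's boundary layer theory predicts an error of order $\nu^{1/4}$ in $L^2$ and an energy dissipation of order $\nu^{1/2}$. We show that both predictions are false for a Baire generic $C^\infty$ force that is flat at $t=0$ and does not depend on $\nu$. Along a sequence of viscosities the error is at least $\nu^{1/6+o(1)}$ and the dissipation is at least $\nu^{1/3+o(1)}$. The proof constructs a boundary layer of thickness close to $\nu^{1/3}$, with a viscous sublayer of thickness close to $\nu^{2/3}$. It is sustained by the Reynolds stress of centrifugally unstable waves, which grow from seeds smaller than any power of $\nu$.
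\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the Navier-Stokes equations
\begin{align}\label{eq:NS}
\begin{cases}
\p_t u+u\cdot \na u-\nu\Delta u+\na p=f,\\
\mathrm{div\,}u=0,\\
u|_{\p D}=0,\qquad u|_{t=0}=0,
\end{cases}
\end{align}
in the periodic pipe $D=\{x_1^2+x_2^2<1\}\times(\mathbb R/2\pi\mathbb Z)$. Here $\nu>0$ is the viscosity and $f$ is a smooth force. The Euler equations are obtained by setting $\nu=0$ and keeping only the boundary condition $u\cdot n=0$. We write $u^\nu[f]$ and $u^0[f]$ for the two solutions.

Without a boundary, the inviscid limit of smooth solutions is well understood. After the work of Kato \cite{K72} and Masmoudi \cite{Mas}, Guo, Li and Yin \cite{GLY} proved convergence in the topology of the data for Besov spaces down to $B^1_{\infty,1}$. These proofs use Lipschitz bounds that are uniform in $\nu$, and a no-slip wall destroys such bounds. Kato \cite{K84} showed that convergence in the energy norm is then equivalent to the vanishing of the dissipation. Whether this always happens is a well-known open problem; see \cite{Ke,VY}.

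The expected form of the answer comes from Prandtl's theory. It places the effect of the wall in a layer of thickness $\sqrt\nu$, and so predicts
\begin{align}\label{eq:Pr}
\norm{u^\nu-u^0}_{L^\infty_TL^2}\lesssim\nu^{1/4},\qquad
\nu\int_0^T\norm{\na u^\nu}_{L^2}^2\,dt\lesssim\nu^{1/2}.
\end{align}
This picture has been justified, in various forms, for analytic data \cite{SC,KVW}, for vorticity initially away from the wall \cite{Mae}, for Gevrey perturbations of certain shear layers \cite{GMM}, and for symmetric flows in a pipe \cite{MT}. In the other direction, the linearized Prandtl equation is ill-posed in Sobolev spaces \cite{GD}. Grenier \cite{Gr} and Grenier and Nguyen \cite{GN} proved that Prandtl's expansion is nonlinearly unstable, the latter in $L^\infty$, using data and forces that depend on $\nu$. These instabilities remain inside a layer of Prandtl's thickness and are compatible with the first bound in \eqref{eq:Pr}. We know of no earlier example of smooth data in a smooth domain for which \eqref{eq:Pr} is false.

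We show that \eqref{eq:Pr} fails by a power of $\nu$, for fixed $C^\infty$ data, and that this failure is generic. Let $(r,\theta,z)$ be cylindrical coordinates. For $T>0$, let $X_T$ be the Fr\'echet space of all $f\in C^\infty([0,T]\times\overline D;\mathbb R^3)$ whose derivatives of all orders vanish at $t=0$. These forces are compatible to all orders with the initial and boundary conditions.

\begin{thm}\label{th1.1}
The following statements hold.

1) (Instability of the laminar layer): let $\Om_E\in C^\infty(\mathbb R)$ be nondecreasing and zero for $t\le0$, and let $\Om_E'(t_*)>0$. Put $f_0=\Om_E'(t)\,re_\theta$, so that $u^0[f_0]=\Om_E(t)\,re_\theta$. Let $\alpha>\frac16$ and $N\ge1$. For every sufficiently small $\nu$ there is $g^\nu\in C_c^\infty((0,\infty)\times\overline D)$ with $\norm{g^\nu}_{C^N}\le\nu^N$ such that $u^\nu=u^\nu[f_0+g^\nu]$ is smooth on $[0,t_*]\times\overline D$ and
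\begin{gather}
\int_0^{t_*}\norm{u^\nu-u^0[f_0]}_{L^2}\,dt\ge\nu^{\alpha},\qquad
\nu\int_0^{t_*}\norm{\na u^\nu}_{L^2}^2\,dt\ge\nu^{2\alpha},\label{A1}\\
\norm{(u^\nu-u^0[f_0])(t_*)}_{L^2}\ge\nu^\alpha,\qquad
\inf_{\p D}|\na u^\nu(t_*)|\ge\nu^{2\alpha-1}.\label{A2}
\end{gather}

2) (Generic failure of Prandtl's rate): there is a dense $G_\de$ set $\mathcal G\subset X_T$ with the following property. For each $f\in\mathcal G$ there are $\nu_n\to0$ and $t_n\to0$ such that $u^{\nu_n}[f]$ is a strong solution on $[0,t_n]$ and
\begin{align}\label{A3}
\int_0^{t_n}\norm{u^{\nu_n}[f]-u^0[f]}_{L^2}\,dt>\nu_n^{\frac16+\frac1n},\qquad
\nu_n\int_0^{t_n}\norm{\na u^{\nu_n}[f]}_{L^2}^2\,dt>\nu_n^{\frac13+\frac2n}.
\end{align}
\end{thm}

\begin{rem}
In part 2) neither the force nor the initial velocity depends on $\nu$. Let $f\in\mathcal G$, let $[0,T']$ be any interval on which $u^0[f]$ is smooth, and let $u^\nu$ be any Leray-Hopf solutions. By weak-strong uniqueness,
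\[
\limsup_{\nu\to0}\ \nu^{-\alpha}\norm{u^\nu-u^0[f]}_{L^p(0,T';L^2)}=\infty\qquad
\text{for all }\alpha>\tfrac16,\ 1\le p\le\infty .
\]
A Prandtl corrector has $L^2$ norm $O(\nu^{1/4})$. So the error is larger, by a power of $\nu$, than the term that is supposed to describe it.
\end{rem}

\begin{rem}
If $g^\nu$ is omitted in part 1), the flow is laminar and \eqref{eq:Pr} holds (see Lemma \ref{lem:heat}). A force of size $\nu^N$ thus raises the wall stress from $\nu^{1/2}$ to almost $\nu^{1/3}$. In the analogy between rotating flow and convection, this is the exponent of Malkus's law $Nu\sim Ra^{1/3}$ \cite{Mal}.
\end{rem}

\begin{rem}
The theorem does not show that the convergence $u^\nu\to u^0$ itself can fail, and we do not claim that $\frac16$ is optimal. The proof uses a force, three space dimensions and the curvature of the wall.
\end{rem}

The exponent has a simple origin. Suppose the shear is of order $1/d$ at distance $d$ from the wall. The centrifugal instability then has growth rate $d^{-1/2}$, which exceeds the viscous rate $\nu/d^2$ when $d\gg\nu^{2/3}$. Waves can therefore carry angular momentum everywhere outside a sublayer of thickness $\nu^{2/3}$, and the viscous flux across that sublayer is $\nu^{1/3}$.

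We first design a mean flow that needs such a flux. We then produce the flux, to any order in $\nu$, by a large number of short wave pulses. Each pulse is amplified, tilted by the shear, and then destroyed by viscosity. Since it begins and ends at a negligible size, a negligible force can create and remove it.

Several of these ideas come from earlier work. Treating a small residual as a force goes back to \cite{Gr}. Hall and Lakin \cite{HL} gave a formal theory of short G\"ortler vortices that reshape a boundary layer. The local waves are those of \cite{CC,LH}, and the expansion around a phase carried by the mean flow is in the sp\nobreak irit of \cite{Ch}. The amplification of tiny high-frequency seeds underlies the blow-up constructions in \cite{CMZ,ABC}. The device of producing a prescribed Reynolds stress by two families of sheared pulses, which grow and then decay by viscosity, is to our knowledge due to \cite{OA}. We use no result from these papers.

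\section{Preliminaries}

Throughout, $\nu$ is small, $\La=\log(1/\nu)$ and $y=1-r$. Constants, including those in $\lesssim$, never depend on $\nu$. We fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. We also use the step $\vs(x)=(1+e^{-\La^2x})^{-1}$, which satisfies
\begin{align}\label{eq:step}
1-\vs(x)=\vs(-x),\qquad \vs(x)\le e^{\La^2x},\qquad
|\vs^{(n)}(x)|\lesssim\La^{2n}\vs(x)\vs(-x)\quad(n\ge1).
\end{align}
A function depending on $\nu$ is \emph{tame with weight} $E>0$, in given variables, if it and each of its derivatives is bounded by $C\La^CE$. Here $C$ may depend on the order of the derivative. When $E=1$ we simply say \emph{tame}. In all our expansions, each step loses a power of $\La$ and gains a power of $\nu$.

Let $\cX$ be a vector space of families indexed by $\nu$, stable under multiplication by bounded functions of $\nu$. We call a map $\cX\to\cX$ \emph{polynomial} if it is a constant plus a finite sum of terms $B(Z,\dots,Z)$, where $B:\cX^i\to\cX$ is multilinear for each $\nu$.

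\begin{lem}\label{lem:it}
Let $\cN=\cN_0+\kappa\cN_1$, where $\cN_0,\cN_1$ are polynomial and $0<\kappa=\kappa(\nu)\le1$. Suppose that $\cN_0(Z_0)=0$ and that the linearization $\cN_0'(Z_0)$ maps $\cX$ onto $\cX$. Then for every $n\ge1$ there is $Z\in Z_0+\kappa\cX$ with $\cN(Z)\in\kappa^n\cX$.
\end{lem}

\begin{proof}
For $n=1$ take $Z=Z_0$. If $\cN(Z)=\kappa^ne$, choose $Z'$ with $\cN_0'(Z_0)Z'=-e$. Since $Z-Z_0\in\kappa\cX$, expanding gives $\cN(Z+\kappa^nZ')\in\kappa^{n+1}\cX$.
\end{proof}

A circular flow $r\Theta(r,t)e_\theta$ solves the unforced Navier-Stokes equations exactly when
\begin{align}\label{eq:heat}
\p_t\Theta=\nu r^{-3}\p_r(r^3\p_r\Theta).
\end{align}

\begin{lem}\label{lem:heat}
Let $b(t)$ be smooth and zero for $t\le t'$. Let $\Theta$ be the regular solution of \eqref{eq:heat} in $r\le1$ with $\Theta(1,t)=b(t)$ and $\Theta=0$ for $t\le t'$. We work on a bounded time interval.

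1) If $0<\vartheta\le1$ and $|b^{(i)}|\le B\vartheta^{-i}$ for $i\le m+n$, then for $r\ge\frac12$
\[
|\p_r^n\p_t^m\Theta|\lesssim B\,\vartheta^{-m}(\nu\vartheta)^{-n/2}
\min\Big\{1,\ \exp\Big(\frac{5(t-t')}{\vartheta}-\frac{y}{2\sqrt{\nu\vartheta}}\Big)\Big\}.
\]

2) If $b=\Om_E$ is as in Theorem \ref{th1.1}, then $\Theta\ge0$ and $\p_r\Theta\ge0$. Moreover, there is $c_0>0$ such that $\p_r\Theta\gtrsim\nu^{-1/2}$ for $y\le c_0\sqrt\nu$ and $|t-t_*|\le c_0$.
\end{lem}

\begin{proof}
Equation \eqref{eq:heat} is the radial heat equation in the unit ball of $\mathbb R^4$, so $\Theta$ is a smooth function of $(r^2,t)$. Put $l=\sqrt{\nu\vartheta}$. Constants and $\exp(5(t-t')/\vartheta-(1-r^2)/2l)$ are supersolutions. Comparing $\p_t^m\Theta$ with them gives 1) for $n=0$. The radial derivatives follow from $\Theta_{rr}+3\Theta_r/r=\Theta_t/\nu$, by interpolation on intervals of length $l$.

In 2), the maximum principle gives $\Theta_t\ge0$. For $t$ near $t_*$ we have $\Theta_t\gtrsim1$ at the wall, and $|\Theta_{tr}|\lesssim\nu^{-1/2}$ by 1). Hence $\Theta_t\gtrsim1$ for $y\le2c_0\sqrt\nu$. Now use $\nu r^3\Theta_r=\int_0^rr'^3\Theta_t\,dr'$.
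\end{proof}

Next we compute the residual of a helical wave. For a $2\pi$-periodic function of $\ph$, let $\av{\cdot}$ be its mean and $\{\cdot\}$ the function minus its mean. Let $\p_\ph^{-1}$ denote the primitive with mean zero.

Let $V=r\Om$ and $W$ be functions of $(r,t)$, let $m$ and $k\ne0$ be integers, and let $\phi(r,t)$ satisfy $\phi_t+m\Om+kW=0$. Let $a,b$ be functions of $(r,t,\ph)$ with mean zero, compactly supported in $0<r<1$. Define
\begin{align}\label{eq:c}
kc=-\phi_ra-\frac mrb-\frac1r\p_\ph^{-1}\p_r(ra),
\end{align}
and
\begin{gather*}
\sD=\p_r+\phi_r\p_\ph,\qquad
\sN=a\p_r-\frac1r\big(\p_\ph^{-1}\p_r(ra)\big)\p_\ph,\\
\Delta=\sD^2+\frac1r\sD+\Big(k^2+\frac{m^2}{r^2}\Big)\p_\ph^2 .
\end{gather*}
Finally, set
\begin{align}\label{eq:E}
\begin{split}
E_r&=a_t-2\Om b+\{\sN a-b^2/r\}-\nu\big(\Delta a-r^{-2}a-2mr^{-2}b_\ph\big),\\
E_\theta&=b_t+(r\Om_r+2\Om)a+\{\sN b+ab/r\}-\nu\big(\Delta b-r^{-2}b+2mr^{-2}a_\ph\big),\\
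E_z&=c_t+W_ra+\{\sN c\}-\nu\Delta c .
\end{split}
\end{align}

\begin{lem}\label{lem:hel}
The field $u=ae_r+(V+b)e_\theta+(W+c)e_z$, evaluated at $\ph=m\theta+kz+\phi$, is divergence free. For a suitable pressure,
\[
\p_tu+u\cdot\na u-\nu\Delta u+\na p=R_1e_r+(R_2+R_3)e_\theta+R_4e_z,
\]
where
\begin{align*}
R_1&=E_r-k^{-1}\sD\p_\ph^{-1}E_z,&
R_3&=V_t+r^{-2}\p_r\big(r^2\av{ab}-\nu r^3\Om_r\big),\\
R_2&=E_\theta-\frac m{kr}E_z,&
R_4&=W_t+r^{-1}\p_r\big(r\av{ac}-\nu rW_r\big).
\end{align*}
For several waves with disjoint supports in $(r,t)$, the same holds with $R_1$, $R_2$, $\av{ab}$ and $\av{ac}$ summed over the waves.
\end{lem}

\begin{proof}
On functions of $(r,t,\ph)$, the physical derivatives $\p_r,\p_\theta,\p_z$ act as $\sD,m\p_\ph,k\p_\ph$, and $\p_t+\Om\p_\theta+W\p_z$ acts as $\p_t$. So \eqref{eq:c} is the condition $\mathrm{div\,}u=0$, and it gives $a\sD+(mb/r+kc)\p_\ph=\sN$. By the equations in cylindrical coordinates, the oscillating part of the residual is $(E_r+\sD\tilde p,\ E_\theta+m\tilde p_\ph/r,\ E_z+k\tilde p_\ph)$, where $\tilde p=\{p\}$. We take $\tilde p=-k^{-1}\p_\ph^{-1}E_z$. The means of the $\theta$ and $z$ components, written in conservative form, are $R_3$ and $R_4$. The mean of the radial component depends only on $(r,t)$ and is removed by $\av p$.
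\end{proof}

The next lemma describes one pulse. For $|\tau|\le\La^2/2$ let
\begin{gather*}
s_0=1+\frac\tau{\La^2},\qquad \rho=1+s_0^2,\qquad \beta=2^{-3/2},\\
\cD=\p_\tau-\beta\rho\,\p_\ph^2,\qquad
P(\tau)=\exp\int_0^\tau(\rho^{-1/2}-\beta\rho)\,d\tau'.
\end{gather*}
The integrand vanishes at $s_0=1$, and its derivative in $s_0$ is negative on $[\frac12,\frac32]$. Thus
\begin{align}\label{eq:P}
e^{-C\tau^2/\La^2}\le P(\tau)\le e^{-\tau^2/(C\La^2)}.
\end{align}
We consider the system
\begin{align}\label{eq:ode}
\cD(\rho\,\sa)-\sbb=e_1,\qquad \cD\sbb-\sa=e_2 .
\end{align}

\begin{lem}\label{lem:ode}
1) For $e_1=e_2=0$ there is a solution $(\sa_0(\tau),\sbb_0(\tau))\cos\ph$ which is tame with weight $P$ and satisfies $\sa_0,\sbb_0\gtrsim P$.

2) Let $e_1,e_2$ be trigonometric polynomials in $\ph$ with mean zero and bounded degree, which are tame in $(x,\tau)$ with weight $e^{-x^2}P(\tau)$. Then \eqref{eq:ode} has a solution with the same properties.
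\end{lem}

\begin{proof}
In the unknowns $(\rho^{1/2}\sa,\sbb)$, the $n$-th Fourier mode of the homogeneous system is a linear ODE with matrix
\[
\begin{pmatrix}-\beta\rho n^2-\rho'/2\rho&\rho^{-1/2}\\ \rho^{-1/2}&-\beta\rho n^2\end{pmatrix}.
\]
This matrix is symmetric. Since $\rho'>0$, its eigenvalues are at most $P'/P$ when $n\ne0$. So the propagator from $\tau'$ to $\tau\ge\tau'$ has norm at most $P(\tau)/P(\tau')$. Duhamel's formula from $\tau_0=-\La^2/2$ gives 2): derivatives in $x$ commute with the system, and derivatives in $\tau$ are read off from it.

For 1), take $n=1$ and the initial value $P(\tau_0)(1,1)$. The upper bounds follow as before. The off-diagonal entries are positive, and $(\rho(\tau_0)/\rho)^{1/2}P\,(1,1)$ is a subsolution. This gives the lower bound.
\end{proof}

We end with two classical facts.

\begin{lem}\label{lem:std}
1) There is $c_1>0$ such that, for $f\in X_T$, the solution $u^0[f]$ exists and is smooth on $[0,T_f]$, where $T_f=\min\{T,c_1(1+\norm f_{L^\infty_TH^3})^{-1}\}$. For $t\le\min\{T_f,T_{\tilde f}\}$,
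\[
\norm{(u^0[\tilde f]-u^0[f])(t)}_{L^2}\le C_f\int_0^t\norm{\tilde f-f}_{L^2}\,dt'.
\]

2) Fix $\nu>0$ and $t\le T$. The set of $f\in X_T$ for which \eqref{eq:NS} has a strong solution, that is, one in $C([0,t];H^1_0)\cap L^2(0,t;H^2)$, is open. This solution depends continuously on $f$ in $C([0,t];H^1_0)$.
\end{lem}

\begin{proof}
Part 1) is the local theory of \cite{EM,Te}, together with the energy estimate for a difference. For 2), the difference $e$ of two strong solutions satisfies
\[
\frac d{dt}\norm{\na e}_{L^2}^2\le C_\nu\big(\norm{u^\nu[f]}_{H^2}^2\norm{\na e}_{L^2}^2+\norm{\na e}_{L^2}^6+\norm{\tilde f-f}_{L^2}^2\big).
\]
We conclude by local existence in $H^1_0$ and a continuity argument.
\end{proof}

\section{Proof of Theorem \ref{th1.1}}

Steps 1--4 prove part 1), and Step 5 deduces part 2). Fix
\[
\epsilon=\min\Big\{\frac1{100},\ \frac19\Big(\alpha-\frac16\Big)\Big\},\qquad \de=\nu^\epsilon .
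\]
We call a function \emph{negligible} if its $C^{N+1}$ norm in the physical variables is $O(\nu^{2N+1})$. Each rescaling below costs at most a fixed power of $1/\nu$ per derivative. Therefore the errors left by Lemma \ref{lem:it}, with $\kappa=\de^{1/2}$ or $\kappa=\de$, are negligible once $n$ is large in terms of $\epsilon$ and $N$. We always choose $n$ in this way. Terms carrying a factor $e^{-\La^2/C}$ are also negligible.

We use the operator
\[
\cH=\p_t-\nu\big(\p_r^2-3r^{-1}\p_r\big).
\]
If $V=r\Om=r^{-2}\p_rM$, then
\begin{align}\label{eq:H}
V_t-\nu r^{-2}\p_r(r^3\Om_r)=r^{-2}\p_r\cH M .
\end{align}

{\bf Step 1.} We construct the mean flow, together with the flux $q>0$ of angular momentum that the waves will have to carry.

The outer edge of the layer will be a front at $y=Y(t)$ moving with speed $v$. The front and the sublayer at the wall will both have thickness $w$, and $\ga$ will be the amplitude. Set
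\begin{gather*}
\eta=\frac{t-t_0}\de,\qquad Y=Y_0e^\eta,\qquad Y_0=\de^{1/4}\nu^{1/2},\\
v=\frac Y\de,\qquad w=\frac\nu v,\qquad \ga=\de\,\vs(\eta),
\end{gather*}
where $t_0$ is determined by $Y(t_*)=\de^{13}\nu^{1/3}$. Since $13\epsilon<\frac16$, the ratio $Y(t_*)/Y_0$ is a positive power of $1/\nu$, and $\de\ll t_*-t_0\le\de\La$. Note that
\[
w/Y=\de^{1/2}e^{-2\eta},\qquad 0\le\ga_\eta/\ga\le\La^2 .
\]
We work in the strip $\{\eta\ge-2,\ t\le t_*+\de,\ 0\le y\le2Y\}$, and put
\[
\xi=\frac{Y-y}w,\qquad \zeta=\frac yw,\qquad \ell=|Y-y|+w,\qquad d=\min\{y+w,\ \ell\}.
\]
Let $\cS$ be the algebra of functions $\psi$ on the strip such that, for all $n,m\geq0$,
\[
|\p_y^n\p_t^m\psi|\lesssim\La^C d^{-n}(v/\ell)^m .
\]
We have $v/\ell\gtrsim1/\de$ in the strip, and $v/\ell\lesssim1/\de$ for $y\le Y/2$. Also $\p_t\xi=v/w+\xi/\de$ and $\p_t\zeta=\zeta/\de$. Hence $\cS$ contains the tame functions of $\eta$. It also contains $\psi(\xi)$ and $\psi(\zeta)$ whenever $|\psi^{(n)}(x)|\lesssim\La^C(1+|x|)^{-n}$ on the relevant range. We now build a potential $M$ from three pieces.

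\emph{(a) The front.} For $\Pi=\Pi(\xi,\eta)$ a direct computation gives
\begin{align}\label{eq:front}
\frac{\cH(\ga w\Pi)}{\ga v}=\Pi_\xi-\Pi_{\xi\xi}
+\frac wY\Big(\Pi_\eta+\xi\Pi_\xi-\Pi+\frac{\ga_\eta}\ga\Pi\Big)+\frac{3w}r\Pi_\xi .
\end{align}
Fix a smooth nondecreasing function $L$ with $L=1$ for $\xi\le-1$ and $L=\log(\xi+3)$ for $\xi\ge0$. Put $K=\vs L$, and define $\Pi_0$ by
\[
\Pi_0'(\xi)=\int_0^\infty e^{-x}K(\xi+x)\,dx,\qquad \Pi_0(-\infty)=0 .
\]
Then $\Pi_0'-\Pi_0''=K$, and $\Pi_0$ is positive, increasing and convex. By \eqref{eq:step}, $K$ and $\Pi_0$ are tame with weight $e^\xi$ for $\xi\le3$. Moreover $K$, $\Pi_0'$, $\frac wY\Pi_0$ and $\frac wY\xi\Pi_0'$ belong to $\cS$. Since $K'\ge\frac1{2(\xi+3)}$ for $\xi\ge0$, we have
\begin{align}\label{eq:conv}
\Pi_0''\gtrsim w/\ell\qquad(\xi\ge-1).
\end{align}

We apply Lemma \ref{lem:it}, with $\kappa=\de^{1/2}$ and $Z_0=\Pi_0$, to the equation $\cH(\ga w\Pi)/(\ga v)=K$. The space is that of functions of $(\xi,\eta)$ on $-\La^2\le\xi\le3$ which are tame with weight $e^\xi$. The operator $\p_\xi-\p_\xi^2$ maps this space onto itself, as one sees by solving with zero Cauchy data at $\xi=-\La^2$. We obtain $\Pi=\Pi_0+\de^{1/2}\Pi_1$. Cut off $\Pi_1$ smoothly between $\xi=2$ and $\xi=3$, and cut off the sum between $\xi=-\La^2/2$ and $\xi=-\La^2$. Call the result $M_1/(\ga w)$.

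Then $\cH M_1-\ga vK$ is negligible for $\xi\le2$. For $\xi\ge1$, by \eqref{eq:front},
\begin{align}\label{eq:q1}
\frac{\cH M_1}{\ga v}\in K+\frac wY\Big(\xi\Pi_0'-\Pi_0+\frac{\ga_\eta}\ga\Pi_0\Big)+\de^{1/2}\cS .
\end{align}
By convexity, $\xi\Pi_0'-\Pi_0\ge-\Pi_0(0)$. So the right side of \eqref{eq:q1} is at least $1$.

\emph{(b) Additional shear near the wall.} Let
\[
M_2=\de^{1/4}\ga\int_y^\infty(y'-y)\,\frac{\chi(2y'/Y)}{y'+w}\,dy' .
\]
This function is nonnegative and supported in $y\le Y/2$. We have $M_2\in\de^{1/4}\ga Y\cS$ and $\p_rM_2\in\de^{1/4}\ga\cS$. Since $Y/\de=v$ and $\nu=vw$, we also have $\cH M_2\in\de^{1/4}\ga v\cS$.

Let $\hat q$ be equal to $\ga vK$ for $\xi\le1$ and to $\cH(M_1+M_2)$ for $\xi\ge2$, the two being joined by a fixed partition of unity in $\xi$. Then $\cH(M_1+M_2)-\hat q$ is negligible, and
\[
\hat q=\ga v\,\vs(\xi)\,\tilde q,\qquad \tilde q\in\cS,\qquad \tilde q\ge\tfrac12 .
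\]

\emph{(c) The sublayer.} No wave can carry the flux next to the wall, so we define
\begin{align}\label{eq:q}
q=\vs(\zeta-2)\,\hat q=\de v\,\vs(\eta)\vs(\xi)\vs(\zeta-2)\,\tilde q .
\end{align}
Up to a negligible term, $\hat q-q$ equals $\ga vR$, where $R=\chi(\zeta/6)\vs(2-\zeta)\vs(\xi)\tilde q$. This function is nonnegative and tame in $(\zeta,\eta)$. For $\Pi=\Pi(\zeta,\eta)$,
\[
\frac{\cH(\ga w\Pi)}{\ga v}=-\Pi_{\zeta\zeta}
+\frac wY\Big(\Pi_\eta+\zeta\Pi_\zeta-\Pi+\frac{\ga_\eta}\ga\Pi\Big)-\frac{3w}r\Pi_\zeta .
\]
Apply Lemma \ref{lem:it} in the space of tame functions on $\zeta\ge0$ that vanish for $\zeta\ge6$, inverting $\p_\zeta^2$ by integration from $\zeta=6$. We obtain $M_3=\ga w\Pi$ such that $\cH M_3+\ga vR$ is negligible and $\Pi_{\zeta\zeta}=R+O(\de^{1/2}\La^C)$.

Let $M$ be $M_1+M_2+M_3$, multiplied by a smooth function of $\eta$ that is $0$ near $\eta=-2$ and $1$ for $\eta\ge-1$. Extend $M$ by zero to $\eta\le-2$ and to $y\ge2Y$. Then
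\begin{align}\label{eq:M}
\p_rM\in\de\cS,\qquad \cH M-q\ \text{ is negligible in the strip}.
\end{align}

\emph{(d) The mean flow.} Let $\Theta_1$ and $\Theta_2$ be the solutions in Lemma \ref{lem:heat} with boundary values $\Om_E(t)$ and $-\p_rM(1,t)$ respectively. Define
\begin{align}\label{eq:Om}
\bar\Om=\Om_E-\Theta_1-\Theta_2-r^{-3}\p_rM,\qquad S=-r\p_r\bar\Om .
\end{align}
Then $\bar\Om(1,t)=0$. We claim that on the set
\[
\cA=\{\eta\ge-1,\ t\le t_*+\de,\ w\le y\le Y+w\}
\]
we have
\begin{gather}
\de^2\le\bar\Om\lesssim1,\qquad S\ge\de^2/d,\qquad 0<q\le v,\qquad
\nu/d\le v\lesssim\de^{18}d^{1/2},\label{B1}\\
|\p_y^n\p_t^m\bar\Om|+q^{-1}|\p_y^n\p_t^mq|\lesssim\La^C(\de d)^{-n}(v/d)^m .\label{B2}
\end{gather}

The bounds on $q$ follow from \eqref{eq:q} and \eqref{eq:step}. Next, $d\ge w=\nu/v$ and $v\lesssim\de^{12}\nu^{1/3}$, so $vd^{-1/2}\le v^{3/2}\nu^{-1/2}\lesssim\de^{18}$.

Lemma \ref{lem:heat} with $\vartheta=1$ gives $|\p_y^n\p_t^m\Theta_1|\lesssim(y+\sqrt\nu)^{-n}\lesssim d^{-n}$. With $\vartheta=\de$ it gives
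\begin{align}\label{eq:Th2}
|\p_y^n\p_t^m\Theta_2|\lesssim\La^C\de^{1-m}(\nu\de)^{-n/2}.
\end{align}
It also shows that all derivatives of $\Theta_2$ are smaller than any power of $\nu$ for $y\ge Y_0$, because $Y_0/\sqrt{\nu\de}=\de^{-1/4}$ and $\eta\lesssim\La$. For $y\le Y_0$ we have $d\lesssim\sqrt\nu$. Together with \eqref{eq:M}, these facts prove \eqref{B2} and $\bar\Om\lesssim1$.

It remains to prove the lower bounds. Let $\eta\ge-1$ and $0\le y\le Y+w$. By \eqref{eq:conv}, $\p_r^2M_1\gtrsim\ga/\ell$. The function $\p_r^2M_2$ is nonnegative, and equals $\de^{1/4}\ga/(y+w)$ for $y\le Y/4$. The function $\p_r^2M_3$ is supported in $y\le6w$ and is at least $-C\La^C\de^{1/2}\ga/w$. Finally, $|\p_rM|\lesssim\ga\La^C\ll\de^{1/4}\ga/d$. Therefore
\[
r\p_r(r^{-3}\p_rM)\gtrsim\de^{1/4}\ga/d .
\]
By Lemma \ref{lem:heat} and \eqref{eq:Th2}, we have $\p_r(\Theta_1+\Theta_2)\gtrsim\nu^{-1/2}$ for $y\le c_0\sqrt\nu$, and $\p_r(\Theta_1+\Theta_2)\ge-\nu$ elsewhere in the strip.

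If $\eta\ge0$, then $\ga\ge\de/2$, and so $S\gtrsim\de^{5/4}/d$. If $\eta\le0$, then $y\le2Y_0\le c_0\sqrt\nu$ and $d\ge w\ge\de^{3/4}\sqrt\nu$, and so $S\gtrsim\de^{3/4}/d$. Integrating from the wall gives $\bar\Om\gtrsim\de^{5/4}$ for $y\ge w$. This proves \eqref{B1}.

Since $R\ge\frac14$ for $\zeta\le1$, the same argument also gives
\begin{align}\label{eq:wall}
S\gtrsim\de/w\qquad(\eta\ge0,\ 0\le y\le w).
\end{align}

{\bf Step 2.} We divide the flux among small boxes, and give each box its own time slots.

Let
\[
\cA_0=\{\eta\ge-\tfrac12,\ t\le t_*+\tfrac\de2,\ \tfrac32w\le y\le Y+\tfrac12w\}.
\]
By \eqref{eq:q}, $q$ is negligible in the part of the strip with $t\le t_*+\de/2$ that lies outside $\cA_0$. On $\cA$ define a length and a growth rate by
\[
h=\de^5d,\qquad \si=(2\bar\Om S)^{1/2}\ge\de^2d^{-1/2}.
\]
From \eqref{B1}, \eqref{B2} and $d\le2Y$ we get
\begin{align}\label{eq:small}
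\frac v{\si d}\lesssim\de^{16},\qquad
\frac\nu{\si h^2}\lesssim\de^6,\qquad
\frac q{S\si h^2}\lesssim\de^4,\qquad
\frac{Sh}{\bar\Om}\le\de,\qquad
\frac\si S\le\de .
\end{align}

Given a centre $(r',t')\in\cA_0$, we use the variables $x=(r-r')/h$ and $\tau=\si(t-t')$, with $h$ and $\si$ evaluated at the centre. We define
\begin{align*}
\text{the box:}&\quad |x|\le\La,\ \ |\tau|\le\La^4;\\
\text{the core:}&\quad |x|\le1,\ \ |\tau|\le\La^4/4;\\
\text{the kernel:}&\quad |x|\le\tfrac14,\ \ |\tau|\le\La^4/16 .
\end{align*}
Across a box, $y$, $Y$ and $w$ change by $O(\La\de^5d)$, and $\eta$ changes by $O(\La^4\de^{16})$. So the box lies in the interior of $\cA$, and $d$ and $v$ vary on it by factors $1+o(1)$. By \eqref{B1}, \eqref{B2} and \eqref{eq:small}, each of $\bar\Om$, $S$ and $q$ has on the box the form
\begin{align}\label{eq:slow}
(\text{value at the centre})\times\big(1+\de\times\text{a tame function of }(x,\tau)\big).
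\end{align}
In particular, if two boxes meet, their values of $h,\si,S,q$ agree up to factors $1+o(1)$.

Choose a maximal family of centres $(r_j,t_j)\in\cA_0$, $j\geq 1$, with disjoint kernels. This family is finite, and its cores cover $\cA_0$. Comparing areas of kernels shows that each box $B_j$ meets at most $C\La$ others. From now on a subscript $j$ on $h,\si,\bar\Om,S,q$ denotes the value at the $j$-th centre, and all bounds are uniform in $j$.

In the variables of $B_j$ put
\[
\chi_j=\chi(x/\La),\qquad \psi_j=e^{-2x^2}\chi(\tau/\La^4),\qquad \kappa_j=\chi(x/2)\chi(2\tau/\La^4),
\]
and let $\Sigma=\sum_j\chi_j\psi_j+\prod_j(1-\kappa_j)$. Then $e^{-8}\le\Sigma\lesssim\La$ everywhere, and $\Sigma$ is tame on each box. On $B_j$ define
\[
\mathsf q_j=\frac{q\,\psi_j}{q_j\Sigma}.
\]
This function is tame with weight $e^{-2x^2}$, and $\int\mathsf q_j\,d\tau\gtrsim e^{-2x^2}$. Since $\kappa_j=1$ on the $j$-th core,
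\begin{align}\label{eq:part}
q-\sum_j\chi_jq_j\mathsf q_j\quad\text{is negligible for }t\le t_*+\de/2 .
\end{align}

We now treat the boxes one after another. In $B_j$ we choose two disjoint closed intervals, or slots,
\[
I_j^\pm=\{|\tau-\tau_j^\pm|\le\La^2/2\}\subset\{|\tau|\le\La^4/2\}.
\]
We require them to be disjoint, in physical time, from the slots already chosen in boxes that meet $B_j$. This is possible because those slots rule out a set of values of $\tau_j^\pm$ of length only $O(\La^3)$. The rectangles $\{|x|\le\La,\ \tau\in I_j^\pm\}$ are then pairwise disjoint in the $(r,t)$ plane. Let $\chi_j^\pm=\chi(2(\tau-\tau_j^\pm)/\La^2)$. On $I_j^\pm$ we use the objects $s_0,\rho,\cD,P,\sa_0,\sbb_0$ of Lemma \ref{lem:ode}, translated by $\tau_j^\pm$.

{\bf Step 3.} We construct waves that carry the flux.

Let $k_j$ be the integer nearest to $(\beta\si_j/\nu)^{1/2}$, let $m_j$ be the integer nearest to $k_j\si_j/(S_j\La^2)$, and let $U_j=(q_j\si_j/S_j)^{1/2}$. By \eqref{eq:small},
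\begin{align}\label{eq:small2}
\frac1{k_jh_j}\lesssim\de^3,\qquad \frac{U_j}{\si_jh_j}\lesssim\de^2,\qquad m_j\gtrsim\de^{-3}\La^{-2}.
\end{align}
For the last bound we used $\si^2/(Sh)^2=2\bar\Om/(Sh^2)\ge1$.

The unknown is a family $Z=(\sa_j^\pm,\sbb_j^\pm,\sF_j,\sG_j)_j$. It belongs to the space $\cX$ defined by the following two conditions.
\begin{itemize}
\item The \emph{wave profiles} $\sa_j^\pm,\sbb_j^\pm$ are defined for $|x|\le\La$ and $\tau\in I_j^\pm$. They are real trigonometric polynomials in $\ph$, with mean zero and with degree bounded independently of $\nu$ and $j$. They are tame with weight $e^{-x^2}P$.
\item The \emph{mean profiles} $\sF_j,\sG_j$ are defined for $|x|\le\La$ and $\tau\in\mathbb R$. They vanish for $|\tau|\ge\La^4$, and are tame with weight $e^{-2x^2}$.
\end{itemize}

Given $Z$, define the total mean flow by
\begin{gather*}
V=r\Om=r\bar\Om+r^{-2}\p_rF,\qquad W=r^{-1}\p_rG,\\
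F=\sum_j\frac{q_j}{\si_j}\chi_j\sF_j,\qquad G=\sum_j\frac{q_j}{S_j}\chi_j\sG_j .
\end{gather*}
In the slot $I_j^\pm$ we place a wave as in Lemma \ref{lem:hel}, with $(m,k)=(m_j,\pm k_j)$ and
\begin{align}\label{eq:wave}
a=U_j\sa_j^\pm,\qquad b=\frac{U_jS_j}{\si_j}\sbb_j^\pm,\qquad \phi=k_j(r-r_j)\ \text{ at }\tau=\tau_j^\pm .
\end{align}
Its third component $c=\pm U_j\scc_j^\pm$ is given by \eqref{eq:c}. Later, $a$ and $b$ will be multiplied by $\chi_j\chi_j^\pm$.

We compute the residuals in the slot $I_j^+$, omitting the indices. The slot $I_j^-$ is reduced to this case by the reflection $z\mapsto-z$, which changes the signs of $W$ and $c$. We write $\oo$ for any expression of the form $\de$ times a tame function that depends polynomially on $Z$.

The corrections $F$ and $G$ on $B_j$ come from $O(\La)$ boxes with comparable scales. So \eqref{eq:small}, \eqref{eq:slow} and \eqref{eq:small2} give
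\begin{gather*}
r=1+\oo,\qquad \Om=\bar\Om_j(1+\oo),\qquad -r\Om_r=S_j(1+\oo),\qquad W_r=\si_j\,\oo,\\
\nu k^2=\beta\si_j(1+\oo),\qquad \frac m{kr}=\frac{\si_j}{S_j\La^2}(1+\oo).
\end{gather*}
The tilt $s=\phi_r/k$ satisfies $\p_ts=-\frac mk\Om_r-W_r$. Hence $\p_\tau s=\La^{-2}+\oo$ and $s=s_0+\oo$. Moreover $\sD=k\big(s\p_\ph+(kh)^{-1}\p_x\big)$, and \eqref{eq:c} becomes
\[
\scc=\scc_0+\oo,\qquad \scc_0:=-s_0\sa-\La^{-2}\sbb .
\]
We insert this in \eqref{eq:E} and use $\si_j^2=2\bar\Om_jS_j$. The result is
\begin{align}\label{eq:E2}
\frac{E_r}{\si U}=\cD\sa-\sbb+\oo,\qquad
\frac{E_\theta}{SU}=\cD\sbb-\sa+\oo,\qquad
\frac{E_z}{\si U}=\cD\scc_0+\oo .
\end{align}
Indeed, with these normalizations the remaining terms carry the following factors, each of which is $O(\de)$:
\begin{itemize}
\item $U/(\si h)$ for the terms containing $\sN$, and $U/\si$ for $ab/r$;
\item $\frac U{\si h}\cdot\frac{Sh}{2\bar\Om}$ for $b^2/r$;
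\item $(\si/S)^2$ for $2\Om a$;
\item $(kh)^{-1}$, $k^{-1}$ or $(\si/S)^2$ for the viscous terms other than $\nu k^2(1+s^2)\p_\ph^2$.
\end{itemize}
In addition, $k^{-1}\sD\p_\ph^{-1}=s+(kh)^{-1}\p_x\p_\ph^{-1}$, and $\frac m{kr}E_z/(SU)$ carries the factor $(\si/S)^2$. Since $\rho'=2s_0\La^{-2}$, we have the identity
\[
\cD\sa-\sbb-s_0\cD\scc_0=\cD(\rho\,\sa)-\sbb+s_0\La^{-2}(\cD\sbb-\sa).
\]
The oscillating residuals in Lemma \ref{lem:hel} therefore satisfy
\begin{align}\label{N1}
\frac{R_1}{\si U}-\frac{s_0}{\La^2}\frac{R_2}{SU}=\cD(\rho\,\sa)-\sbb+\oo,\qquad
\frac{R_2}{SU}=\cD\sbb-\sa+\oo .
\end{align}
Each remainder here has mean zero in $\ph$, and each of its terms contains a wave profile of this slot as a factor. So it is $\de$ times a function in the class of wave profiles.

For the means, we attach to $B_j$ the two expressions
\begin{align}\label{N2}
\begin{split}
\frac1{\si_j}\cH\sF_j+r^2\sum_\pm(\chi^\pm)^2\av{\sa^\pm\sbb^\pm}-\mathsf q_j
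&=\p_\tau\sF_j+\sum_\pm(\chi^\pm)^2\av{\sa^\pm\sbb^\pm}-\mathsf q_j+\oo,\\
\frac1{\si_j}\cH'\sG_j+r\sum_\pm\pm(\chi^\pm)^2\av{\sa^\pm\scc^\pm}
&=\p_\tau\sG_j+\sum_\pm\pm(\chi^\pm)^2\av{\sa^\pm\scc_0^\pm}+\oo,
\end{split}
\end{align}
where $\cH'=\p_t-\nu(\p_r^2-r^{-1}\p_r)$. We used $\nu/(\si h^2)\lesssim\de^6$. Each term of these remainders is linear in $\sF_j$ or $\sG_j$, or contains $(\chi^\pm)^2$ and two wave profiles. So the remainders are $\de$ times functions in the class of mean profiles.

Taken over all boxes and slots, \eqref{N1} and \eqref{N2} define a map $\cN=\cN_0+\de\cN_1$ from $\cX$ to $\cX$. Here $\cN_0$ consists of the displayed terms on the right, and both $\cN_0$ and $\cN_1$ are polynomial. Different boxes are coupled only through $\cN_1$. We now check the hypotheses of Lemma \ref{lem:it}, one box at a time.

\emph{A zero of $\cN_0$.} Let
\[
J_1=\frac12\int(\chi^\pm)^2\sa_0\sbb_0\,d\tau,\qquad
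J_2=\frac12\int(\chi^\pm)^2\sa_0(s_0\sa_0+\La^{-2}\sbb_0)\,d\tau .
\]
These numbers do not depend on the slot. By Lemma \ref{lem:ode} and \eqref{eq:P}, $1\lesssim J_1,J_2\lesssim\La^C$. Define
\[
A(x)=\Big(\frac1{2J_1}\int\mathsf q_j\,d\tau\Big)^{1/2}.
\]
By Step 2, both $e^{x^2}A$ and its reciprocal are tame. In both slots take $(\sa^\pm,\sbb^\pm)=A(x)(\sa_0,\sbb_0)\cos\ph$. The leading parts of \eqref{N1} then vanish.

In the first line of \eqref{N2}, the terms other than $\p_\tau\sF_j$ have integral $2A^2J_1-\int\mathsf q_j\,d\tau=0$ in $\tau$. In the second line the corresponding integral is $-A^2J_2+A^2J_2=0$. Integrating in $\tau$ therefore gives mean profiles $\sF_j,\sG_j$, vanishing for $|\tau|\ge\La^4$. This defines $Z_0$ with $\cN_0(Z_0)=0$.

\emph{Surjectivity of $\cN_0'(Z_0)$.} Let a right side $(e_1^\pm,e_2^\pm,e_3,e_4)$ in $\cX$ be given. First solve the wave equations by part 2) of Lemma \ref{lem:ode}. We may then add $A_\pm(x)(\sa_0,\sbb_0)\cos\ph$ in the slot $I^\pm$. This changes the $\tau$-integrals of the two linearized stress terms in \eqref{N2} by
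\[
2AJ_1(A_++A_-)\qquad\text{and}\qquad-2AJ_2(A_+-A_-).
\]
So we can choose $A_\pm$ to make these integrals equal to $\int e_3\,d\tau$ and $\int e_4\,d\tau$. The required changes are tame with weight $e^{-2x^2}$, and hence $A_\pm$ are tame with weight $e^{-x^2}$. The mean equations are now solved by integration in $\tau$, as before.

Lemma \ref{lem:it} gives $Z\in\cX$ with $\cN(Z)\in\de^n\cX$, for $n$ as large as we wish.

{\bf Step 4.} We complete the proof of part 1).

Let $u^\nu$ be the mean flow $Ve_\theta+We_z$ plus all the waves \eqref{eq:wave}, where now $a$ and $b$ are multiplied by $\chi_j\chi_j^\pm$ and $c$ is recomputed from \eqref{eq:c}. This field is smooth and divergence free, and it vanishes at $t=0$. It equals $r\bar\Om e_\theta$ for $y\le w$, so it satisfies the no-slip condition.

The cutoffs change the computations of Step 3 only through terms carrying a weight $e^{-x^2}$ with $|x|\ge\La/2$, or a weight $P$ with $|\tau-\tau_j^\pm|\ge\La^2/4$. By \eqref{eq:P}, these terms are negligible. Hence $R_1$ and $R_2$ are negligible by \eqref{N1}. Next multiply the two lines of \eqref{N2} by $\chi_jq_j$ and $\chi_jU_j^2$ respectively, and sum over $j$. Using \eqref{eq:part}, we find that
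\[
\cH F+r^2\av{ab}-q\qquad\text{and}\qquad\cH'G+r\av{ac}
\]
are negligible for $t\le t_*+\de/2$. On the other hand, \eqref{eq:H} and \eqref{eq:Om} give
\[
R_3=r\Om_E'+r^{-2}\p_r\big(\cH F+r^2\av{ab}-\cH M\big),\qquad
R_4=r^{-1}\p_r\big(\cH'G+r\av{ac}\big).
\]
By \eqref{eq:M} and Lemma \ref{lem:hel}, $u^\nu$ solves \eqref{eq:NS} exactly with a force $f_0+g$. Here $g$ is supported in the strip, and $\norm g_{C^N}\lesssim\nu^{2N+1}$ for $t\le t_*+\de/2$. We obtain $g^\nu$ by cutting off $g$ between $t_*$ and $t_*+\de/2$. This costs a factor $\de^{-N}$, so $\norm{g^\nu}_{C^N}\le\nu^N$.

Now let $t\in[t_*-\de,t_*]$. Then $\ga\ge\de/2$, and $Y$ is comparable to $\de^{13}\nu^{1/3}$. The waves have mean zero in $(\theta,z)$, the potential $F$ vanishes at $y=0$ and $y=2Y$, and $M$ vanishes at $y=2Y$. Thus
\[
\frac1{4\pi^2}\int_{\{y\le2Y\}}(u^0[f_0]-u^\nu)\cdot re_\theta
=M(1,t)+\int_{1-2Y}^1r^3(\Theta_1+\Theta_2)\,dr .
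\]
At the wall, $M_1=\ga w\Pi_0(Y/w)\gtrsim\de Y$, $M_2\ge0$ and $|M_3|\lesssim\de w\La^C$. Also $\Theta_1\ge0$, and the integral of $|\Theta_2|$ is $O(\de Y_0\La^C)$. So the right side is $\gtrsim\de Y$. By the Cauchy-Schwarz inequality,
\[
\norm{(u^\nu-u^0[f_0])(t)}_{L^2}\gtrsim\de\sqrt Y\gtrsim\de^{15/2}\nu^{1/6}.
\]
By \eqref{eq:wall}, for $y\le w$ we have $|\na u^\nu|\gtrsim\de/w=Y/\nu\gtrsim\de^{13}\nu^{-2/3}$. Consequently
\[
\nu\int_{t_*-\de}^{t_*}\norm{\na u^\nu}_{L^2}^2\,dt\gtrsim\frac{\nu\de^3}{w(t_*)}=\de^2Y(t_*)=\de^{15}\nu^{1/3}.
\]
Since $\nu^\alpha\le\de^9\nu^{1/6}$, the bounds \eqref{A1} and \eqref{A2} follow for small $\nu$.

{\bf Step 5.} We remove the dependence of the force on $\nu$.

Let $\mathcal G_n$ be the set of $f\in X_T$ for which there exist $\nu_n<1/n$ and $0<t_n<\min\{T_f,1/n\}$ such that $u^{\nu_n}[f]$ is a strong solution on $[0,t_n]$ and \eqref{A3} holds. By Lemma \ref{lem:std}, $\mathcal G_n$ is open.

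To see that it is dense, fix $f\in X_T$ and a $C^N$ ball centred at $f$, with $N\ge3$. We may assume that $T_{\tilde f}>T_f/2$ for all $\tilde f$ in this ball. The force $f_1=(1-\chi(t/4t_*))f$ vanishes on $[0,2t_*]$. Since $f$ is flat at $t=0$, we have $f_1\to f$ in $C^N$ as $t_*\to0$. Fix $t_*<\min\{T_f/2,1/n\}$ such that $f_1$ lies in the ball. Let
\[
\Om_E'(t)=\lambda\chi\big((t-t_*)/t_*\big),
\]
with $\lambda>0$ so small that $f_1+f_0$ still lies in the ball.

Now apply part 1) with $\alpha=\frac16+\frac1{2n}$. For small $\nu$, the force $\tilde f=f_1+f_0+g^\nu$ lies in the ball, and it equals $f_0+g^\nu$ on $[0,t_*]$. On this interval $\norm{u^0[\tilde f]-u^0[f_0]}_{L^2}\lesssim\nu^N$ by the energy estimate. So \eqref{A1} shows that $\tilde f\in\mathcal G_n$ when $\nu$ is small.

By Baire's theorem, $\mathcal G=\bigcap_n\mathcal G_n$ is a dense $G_\de$ subset of $X_T$. This proves part 2). \qed

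\end{document}
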